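\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\rc}{\mathrm{rc}}
\newcommand{\off}{\mathrm{off}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Actions absorbing the Razak-Jacelon algebra]
{Classification of amenable strongly outer actions absorbing the Razak-Jacelon algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

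\begin{abstract}
Let $\alpha$ and $\beta$ be amenable strongly outer actions of an arbitrary countable discrete group on separable nuclear C$^*$-algebras. We show that $\alpha\otimes\id_{\W\otimes\K}$ and $\beta\otimes\id_{\W\otimes\K}$ are cocycle conjugate if and only if the induced actions on the cones of lower semicontinuous traces are conjugate. Here $\W$ is the Razak-Jacelon algebra. For simple algebras, we also characterize $\W$-absorption by the vanishing of equivariant $KK$-theory. In particular, every countable torsion-free amenable group has exactly one strongly outer action on $\W$ up to cocycle conjugacy.
\end{abstract}
\maketitle

\section{Introduction}

The Razak-Jacelon algebra $\W$ \cite{J} plays the role of the Cuntz algebra $\mathcal{O}_2$ among stably finite C$^*$-algebras: tensoring with it destroys $K$-theory and keeps traces. Robert asked whether, for a separable nuclear C$^*$-algebra $A$, the cone $T(A)$ of lower semicontinuous traces determines $A\otimes\W\otimes\K$. For simple $A$ with traces this follows from \cite{CE} and \cite{EGLN}. A positive answer in general is given in the recent preprint \cite{OAI}.

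On the purely infinite side, the corresponding problem for group actions is well understood. Szab\'o \cite{Sz1} proved an equivariant $\mathcal{O}_2$-absorption theorem for amenable groups, and Suzuki \cite{Su1} extended it to amenable actions of exact groups. Pagliero and Szab\'o \cite{PS} classified amenable, isometrically shift-absorbing, $\mathcal{O}_2$-stable actions on stable separable nuclear C$^*$-algebras by the induced actions on primitive ideal spaces.

For $\W$, Nawata \cite{Na2} proved that $\alpha\otimes\id_\W$ is independent of $\alpha$, up to cocycle conjugacy, when $\alpha$ is a strongly outer action of an amenable group on a simple separable nuclear monotracial C$^*$-algebra. In \cite{Na3} he proved uniqueness of strongly outer actions on $\W$ for the groups obtained from the trivial group by increasing unions and extensions by $\mathbb{Z}$. See also \cite{Na4} for finite groups and \cite{Na5} for single automorphisms. Very recently, Gardella \cite{Ga} classified amenable strongly outer actions of groups with the Haagerup property on unital simple stably finite classifiable C$^*$-algebras. His theorem does not cover projectionless or non-simple algebras.

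Our first result removes three hypotheses from Nawata's theorem: simplicity, uniqueness of the trace, and amenability of the group. Strong outerness for general C$^*$-algebras is defined in Definition \ref{dfn:outer}.

\begin{thmA} (Theorem \ref{thm:A}) \ \\
Let $\alpha$ and $\beta$ be amenable strongly outer actions of a countable discrete group $\Gamma$ on separable nuclear C$^*$-algebras $A$ and $B$. Then $\alpha\otimes\id_{\W\otimes\K}$ and $\beta\otimes\id_{\W\otimes\K}$ are cocycle conjugate if and only if $T(A)$ and $T(B)$ are equivariantly isomorphic as topological cones. Every such isomorphism is induced by a cocycle conjugacy.
\end{thmA}

Let $\mu^\Gamma$ be the Bernoulli shift on $\bigotimes_\Gamma M_{2^\infty}$. It follows that $\alpha\otimes\mu^\Gamma\otimes\id_{\W\otimes\K}$ is classified by the action on $T(A)$ for \emph{every} amenable action $\alpha$. This is the equivariant form of Robert's question. The outerness hypothesis is optimal, since $\alpha\otimes\id_{\W\otimes\K}$ absorbs $\mu^\Gamma$ only if $\alpha$ is strongly outer (Corollary \ref{cor:absorb}). For simple algebras there is a version without $\K$ (Corollary \ref{cor:simple}), which contains \cite[Theorem A]{Na2}. Non-amenable groups have no amenable actions on $\W$ itself, but they have such actions on other stably finite simple C$^*$-algebras \cite{Su2}.

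Nawata characterized his model action by central sequences and an embedding of the crossed product \cite[Theorem B]{Na2}. Our second result replaces these conditions by a $KK$-theoretic one. We write $\Z$ for the Jiang-Su algebra.

\begin{thmB} (Theorem \ref{thm:B} and Corollary \ref{cor:W}) \ \\
Let $\alpha$ be an amenable strongly outer action of a countable discrete group $\Gamma$ on a non-unital simple separable nuclear C$^*$-algebra $A$. Then $\alpha\otimes\id_\Z$ is cocycle conjugate to $\alpha\otimes\id_\W$ if and only if $KK^\Gamma(A,A)=0$. If $\Gamma$ is amenable and torsion-free, then all strongly outer actions of $\Gamma$ on $\W$ are cocycle conjugate.
\end{thmB}

As in \cite{Na2}, we prove a uniqueness theorem and an existence theorem and apply Szab\'o's intertwining argument \cite{Sz2}. We do not use property (SI) or Ocneanu's theorem. Instead we work with finite tuples of intertwiners, measured in the row and column norms. The existence of such tuples is a convex problem, so it can be decided in factor representations, and tuples can be averaged over the group. A free semicircular system then turns a tuple into a single element. This last device comes from Haagerup--Thorbj{\o}rnsen \cite{HT} and Ozawa \cite{Oz}. In the existence theorem we glue two cones, as in \cite{SWW} and \cite{TWW}. Convexity arguments and related gluing also appear, without group actions, in \cite{OAI}. We use the main theorem of \cite{OAI} only for non-simple algebras, and only to obtain a non-equivariant isomorphism.

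Section \ref{sec:pre} fixes notation and introduces tuples. Sections \ref{sec:outer} and \ref{sec:amenable} express strong outerness and amenability in the forms we need. Section \ref{sec:W} isolates the one property of $\W$ that enters the classification. Uniqueness and existence are proved in Sections \ref{sec:unique} and \ref{sec:exist}, and the main results in Section \ref{sec:main}.

\section{Preliminaries}\label{sec:pre}

Throughout, $\Gamma$ is a countable discrete group, and $A$ and $B$ are separable nuclear C$^*$-algebras with $\Gamma$-actions $\alpha$ and $\beta$. We write $\K$ for the compact operators on $\ell^2(\N)$. Approximate units consist of positive contractions. They can be chosen approximately invariant \cite[Lemma 1.4]{Kas}.

\subsection{Group actions}
A \textit{cocycle morphism} $(\varphi,u)$ consists of a homomorphism $\varphi:A\to B$ and unitaries $u_g\in M(B)$ with $u_{gh}=u_g\beta_g(u_h)$ and $\Ad(u_g)\circ\beta_g\circ\varphi=\varphi\circ\alpha_g$. It is a \textit{cocycle conjugacy} if $\varphi$ is an isomorphism.

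For a function $p$ from $\Gamma$ to $A^{**}$, put $(s\cdot p)_g=\alpha_s(p_{s^{-1}g})$. The action $\alpha$ is \textit{amenable} \cite{AD} if there is a net of finitely supported functions $p:\Gamma\to Z(A^{**})_+$ such that
\begin{equation}\label{eq:amenable}
\sum_g p_g=1\quad\text{and}\quad \sum_g|(s\cdot p)_g-p_g|\to0\ \text{ ultraweakly for all } s\in\Gamma .
\end{equation}
All actions of amenable groups are amenable. If $\alpha$ is amenable, so is $\alpha\otimes\beta$.

An automorphism $\theta$ of $A$ is \textit{properly outer} if
$$
\inf\{\|fb\theta(f)\| : f\in H_+,\ \|f\|=1\}=0
$$
for every $b\in A$ and every non-zero hereditary subalgebra $H\subset A$. By \cite[Theorem 6.6 and Lemma 7.1]{OP}, this fails exactly when $\|\theta|_I-\Ad(u)\|<2$ for some non-zero invariant ideal $I$ and some unitary $u\in M(I)$. In that case, by \cite{KR},
\begin{equation}\label{eq:KR}
\theta|_I=\Ad(uw)\ \text{ for a unitary } w\in I^{**}\text{ with } \mathrm{Re}\,w\geq c>0 .
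\end{equation}
For simple $A$, proper outerness is the same as outerness \cite{K}. A factor representation $\pi$ is \textit{traceable} if $\pi(A)''$ is semifinite and $\pi(A)$ contains a non-zero positive element of finite trace.

\begin{dfn}\label{dfn:outer}
An automorphism $\theta$ of $A$ is \textit{strongly outer} if \\
(O1) it induces a properly outer automorphism of $A/P$ for every $\theta$-invariant primitive ideal $P$, and \\
(O2) there is no traceable factor representation $\pi$ such that $\pi\circ\theta=\Ad(u)\circ\pi$ for a unitary $u\in\pi(A)''$. \\
The action $\alpha$ is \textit{strongly outer} if $\alpha_g$ is strongly outer for all $g\neq1$.
\end{dfn}

For simple monotracial algebras this is the definition in \cite{Na2}. For unital simple algebras with traces it follows from the usual definition, as in \cite{Ga}.

\subsection{Traces}
Let $T(A)$ be the topological cone of all lower semicontinuous traces $A_+\to[0,\infty]$; see \cite{ERS}. For a homomorphism $\varphi$, put $T(\varphi)(\tau)=\tau\circ\varphi$. If $D$ is a tensor product of copies of $\W$, $\Z$, $\K$ and UHF algebras, we identify $T(A\otimes D)$ with $T(A)$ by means of the canonical trace of $D$. We use the following non-equivariant results.

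\begin{thm}\label{thm:known}
An isomorphism $T(D)\to T(C)$ of topological cones is induced by an isomorphism $C\to D$ in each of the following cases. \\
(i) $C$ and $D$ are simple, separable, nuclear, stable, $\Z$-stable and $KK$-equivalent to $0$. (See \cite{CE}, \cite[Theorem 7.5]{EGLN} and \cite{Rob}; in the traceless case, see \cite{Ror} and \cite{Ph}.) \\
(ii) $C=A\otimes\W\otimes\K$ and $D=B\otimes\W\otimes\K$. (See \cite[Theorem 1.1]{OAI} and the refinement stated after it.)
\end{thm}

\subsection{Tuples and sequence algebras}
Put $B_\infty=\ell^\infty(\N,B)/c_0(\N,B)\supset B$. The \textit{diagonal argument} is the standard fact that countably many norm conditions can be satisfied exactly in $B_\infty$ if they can be satisfied approximately by elements of a fixed ball.

A \textit{tuple} in $B$ is a finitely supported family $x=(x_i)_i$ in $B$ over a countable index set. For tuples $x,y$ and $b\in M(B)$, we write
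$$
x^*by=\sum_i x_i^*by_i,\qquad xby^*=\sum_i x_iby_i^*,\qquad \|x\|=\max\{\|x^*x\|,\|xx^*\|\}^{1/2}.
$$
Put $x^\dagger=(x_i^*)_i$ and $x\odot y=(x_iy_j)_{i,j}$, so that $\|x\odot y\|\leq\|x\|\|y\|$. Homomorphisms and multiplication by single elements are applied entrywise. The expressions $x^*bx$ and $xbx^*$ are additive under concatenation of tuples.

Let $B_\infty^\rc$ be the space of bounded sequences of tuples modulo null sequences. The lengths of the tuples need not be bounded. All the operations above make sense for $x,y\in B_\infty^\rc$ and $b\in B_\infty$.

\begin{dfn}
Let $\Phi:C\to B_\infty$ and $\Psi:D\to B_\infty$ be homomorphisms from separable C$^*$-algebras. A pair of completely positive maps $S:D\to C$ and $R:C\to D$ \textit{links} $\Phi$ to $\Psi$ if there is $x\in B_\infty^\rc$ such that
\begin{equation}\label{eq:link}
x^*\Psi(d)x=\Phi(S(d))\quad\text{and}\quad x\Phi(c)x^*=\Psi(R(c))\qquad(c\in C,\ d\in D).
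\end{equation}
If $C=D$ and $(\id,\id)$ links $\Phi$ to $\Psi$, we write $\Phi\approx\Psi$.
\end{dfn}

No group action is involved in this definition.

\begin{lem}\label{lem:link}
(i) Suppose that \eqref{eq:link} can be solved up to any given error on any given finite sets. Then it has an exact solution with $\|x\|^2\leq\max\{\|S\|,\|R\|\}$. \\
(ii) The pairs linking $\Phi$ to $\Psi$ form a point-norm closed convex cone. If $(S,R)$ links $\Phi$ to $\Psi$ and $(S',R')$ links $\Psi$ to $\Theta$, then $(R,S)$ links $\Psi$ to $\Phi$ and $(SS',R'R)$ links $\Phi$ to $\Theta$. In particular, $\approx$ is an equivalence relation. \\
(iii) If $\|x\|\leq1$, then $x$ implements $\Phi\approx\Psi$ if and only if
\begin{equation}\label{eq:inter}
x\Phi(a)=\Psi(a)x,\qquad x^*x\Phi(a)=\Phi(a),\qquad xx^*\Psi(a)=\Psi(a)\qquad(a\in C).
\end{equation}
(iv) If $\varphi,\psi:A\to B$ satisfy $\varphi\approx\psi$, then $T(\varphi)=T(\psi)$.
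\end{lem}
\begin{proof}
(i) Choose $e\in C$ and $e'\in D$ from approximate units, and then an approximate solution $x$. Put $y=\Psi(e')x\Phi(e)$. It is again an approximate solution. Moreover, $y^*y$ is close to $\Phi(eS(e'^2)e)$ and $yy^*$ is close to $\Psi(e'R(e^2)e')$. Now apply the diagonal argument.

(ii) Use (i), concatenation, $x^\dagger$ and $x'\odot x$.

(iii) If $x$ implements $\Phi\approx\Psi$, then $z=\Psi(a)x-x\Phi(a)$ satisfies
$$
z^*z=\Phi(a)^*(x^*x-1)\Phi(a)\leq0,\qquad zz^*=\Psi(a)(xx^*-1)\Psi(a)^*\leq0 .
$$
This gives \eqref{eq:inter}. The converse is clear.

(iv) Take $x=(x_n)_n$ with $\|x_n\|\leq1$. For $a\geq0$ and $\tau\in T(B)$, we have $\tau(\varphi(a))\leq\liminf_n\tau(x_n^*\psi(a)x_n)\leq\tau(\psi(a))$. Equality follows by symmetry.
\end{proof}

\section{Strongly outer automorphisms}\label{sec:outer}

In this section we describe strongly outer automorphisms, and automorphisms fixing all traces, in terms of tuples. The first lemma reduces both problems to factor representations. For $y\in(A^{**})^n$, put $|y|^2=\sum_ky_k^*y_k$.

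\begin{lem}\label{lem:local}
Let $Y\subset A^n$ be a non-empty convex set with ultraweak closure $\overline{Y}\subset(A^{**})^n$. Assume the following. \\
(a) For $y,y'\in Y$ and a central projection $z\in A^{**}$, there is $y''\in\overline{Y}$ with $|y''|^2\leq z|y|^2+(1-z)|y'|^2$. \\
(b) For every minimal central projection $z\in A^{**}$, we have $\inf_{y\in\overline{Y}}\|zy\|=0$. \\
Then $0$ is in the norm closure of $Y$.
\end{lem}
\begin{proof}
For $\varrho\in A^*_+$, put $m(\varrho)=\inf_{y\in Y}\varrho(|y|^2)$. By convexity, $\overline{Y}$ is also the $\sigma$-strong closure of $Y$, so the infimum may be taken over $\overline{Y}$. The function $m$ is homogeneous, concave and upper semicontinuous. Suppose that its maximum $c$ on the quasi-state space is positive. The maximizers form a compact convex set of states. Let $\varrho$ be an extreme point of this set.

For a central projection $z$, put $\varrho_1=\varrho(z\,\cdot)$ and $\varrho_2=\varrho-\varrho_1$. By (a),
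$$
c\leq m(\varrho_1)+m(\varrho_2)\leq c\|\varrho_1\|+c\|\varrho_2\|=c .
$$
If both $\varrho_i$ were non-zero, their normalizations would be distinct maximizers, contradicting extremality. Hence $\varrho$ is factorial, and (b) gives $m(\varrho)=0$, a contradiction. Thus $m=0$. So $0$ lies in the weak closure of $Y$, which equals the norm closure.
\end{proof}

If $z$ is a minimal central projection, then $A^{**}z$ is an injective factor with separable predual. In the non-traceable case we use excision of pure states, as in \cite{MS} and \cite{KiR}.

\begin{lem}\label{lem:excise}
Let $C$ be a separable nuclear weakly dense C$^*$-subalgebra of a $\sigma$-finite factor $M$, and suppose that the inclusion is not traceable. Let $\theta\in\mathrm{Aut}(C)$, let $F\subset C$ be finite and let $\eps>0$. \\
(i) There is a bounded sequence of tuples $x_n$ in $M$, of fixed length, such that $x_n^\dagger\to0$ strongly and $\|x_n^*ax_n-\theta(a)\|<\eps$ for $a\in F$. \\
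(ii) If $\theta$ is properly outer and extends to $M$, there is such a sequence satisfying instead $\|x_n^*ax_n-a\|<\eps$ and $\|x_n^*a\theta(x_n)\|<\eps$ for $a\in F$.
\end{lem}
\begin{proof}
Being prime and separable, $C$ has a pure state $\varrho$ with faithful GNS representation. Every completely positive map from $C$ to a matrix algebra is a point-norm limit of sums of compressions of this representation. By nuclearity, $\theta$ and $\id_C$ are therefore point-norm limits of finite sums of maps
$$
V(a)=\sum_{i,j}\varrho(d_i^*ad_j)c_i^*c_j\qquad(c_j,d_j\in C).
$$
We construct one entry of $x_n$ for each summand $V$.

Let $\delta>0$. By \cite[Proposition 2.2]{AAP}, there is $f\in C_+$ of norm one with $\|f(d_i^*ad_j-\varrho(d_i^*ad_j))f\|<\delta$ for all $i,j$ and $a\in F$. The support projection $q\in M$ of $(f-1+\delta)_+$ satisfies $\|fq-q\|\leq\delta$. Hence
$$
\|q(d_i^*ad_j-\varrho(d_i^*ad_j))q\|=O(\delta).
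$$
In case (ii), go through the finitely many elements $b=d_i^*a\theta(d_j)$. For each of them, replace $f$ by a positive element $f'$ of norm one in the hereditary subalgebra generated by $(f-1+\delta)_+$, with $\|f'b\theta(f')\|<\delta$. This makes $q$ smaller. At the end we also have $\|qb\theta(q)\|=O(\delta)$ for all these $b$.

The projection $q$ is infinite because the inclusion is not traceable. So there are isometries $r_n\in M$ with mutually orthogonal ranges under $q$, and $r_n^*\to0$ strongly. For small $\delta$, the entry $\sum_jd_jr_nc_j$ has the required properties.
\end{proof}

We use the following theorems of Connes \cite{C1}, \cite{C2}, \cite{C3} about an injective semifinite factor $M$ with separable predual. A trace preserving automorphism of $M$ is approximately inner. An outer automorphism $\theta$ of $M$ is properly outer on the central sequence algebra $M_\omega$. Consequently, for each $\eps>0$ there is a non-zero projection $p\in M_\omega$ with $\|p\theta(p)\|<\eps$.

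Note also that if $\pi$ is traceable and $M=\pi(A)''$, then products of two elements of $\pi(A)\cap L^2(M)$ span a dense subspace of $L^2(M)$. Indeed, their closed span is a non-zero $M$-bimodule. The next proposition is close to the uniqueness theorems of \cite{CGNN} and \cite{OAI}.

\begin{pro}\label{pro:trivial}
If $\theta\in\mathrm{Aut}(A)$ and $T(\theta)=\id$, then $\theta\approx\id_A$.
\end{pro}
\begin{proof}
Let $F\subset A$ be finite. Let $Y$ be the set of all lists
$$
(x^*\theta(a)x-a,\ xax^*-\theta(a))_{a\in F},
$$
where $x$ is a tuple in $A$. This set is convex. By Kaplansky's theorem, $\overline{Y}$ contains the lists of tuples in $A^{**}$. By Lemma \ref{lem:link}(i), it suffices to verify the hypotheses of Lemma \ref{lem:local}. For (a), concatenate $zx$ and $(1-z)x'$.

For (b), put $M=A^{**}z$ and $C=Az$. Ideals correspond to $\{0,\infty\}$-valued traces, so $\theta$ fixes every ideal and induces an automorphism of $C$. In the traceable case this automorphism preserves the trace of $M$ on $C$. It therefore induces a unitary on $L^2(M)$ and extends to a trace preserving automorphism of $M$. Take unitaries $x_n\in M$ with $\Ad(x_n)\to\theta$.

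In the non-traceable case, apply Lemma \ref{lem:excise}(i) to $\theta^{-1}$ and to $\theta$. This gives $x_n'$ and $x_n''$, and we let $x_n$ be the concatenation of $x_n'$ and $(x_n'')^\dagger$. In both cases, an ultraweak cluster point $y$ of the lists of $x_n$ has $\|zy\|$ as small as we like.
\end{proof}

\begin{pro}\label{pro:free}
An automorphism $\theta$ of $A$ is strongly outer if and only if there is $x\in A_\infty^\rc$ with $\|x\|\leq1$ such that
\begin{equation}\label{eq:free}
x^*ax=xax^*=a\quad\text{and}\quad x^*a\theta(x)=xa\theta(x)^*=0\qquad(a\in A).
\end{equation}
\end{pro}
\begin{proof}
Let $\theta$ be strongly outer. As in Lemma \ref{lem:link}(i), it is enough to solve \eqref{eq:free} approximately, without a norm bound. We apply Lemma \ref{lem:local} to the lists
$$
(x^*ax-a,\ xax^*-a,\ x^*a\theta(x),\ xa\theta(x)^*)_{a\in F}.
$$
Condition (a) follows as before. The last two entries acquire extra factors $\theta(z)$ and $1-\theta(z)$, which only decrease $|y''|^2$.

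For (b), let $z$ be minimal and put $M=A^{**}z$. If $\theta(z)\neq z$, then $z\theta(z)=0$, and $x=z$ works. Otherwise $\theta$ acts on $M$, and the kernel of $A\to M$ is an invariant primitive ideal. In the non-traceable case, (O1) allows us to apply Lemma \ref{lem:excise}(ii), and we concatenate $x_n$ and $x_n^\dagger$. In the traceable case, $\theta$ is outer on $M$ by (O2). Take a non-zero projection $p=(p_n)_n\in M_\omega$ with $\|p\theta(p)\|<\eps$, and put $x_n=\tau_\omega(p)^{-1/2}p_n$. Along $\omega$ we have, ultraweakly,
$$
x_nax_n\to a,\qquad x_na\theta(x_n)\to\frac{\tau_\omega(p\theta(p))}{\tau_\omega(p)}\,a\qquad(a\in M).
$$
The last coefficient is at most $\eps^2$. This proves (b).

Conversely, let $x=(x_n)_n$ satisfy \eqref{eq:free}, with $\|x_n\|\leq1$. By Lemma \ref{lem:link}(iii), $x$ commutes with $A$. Suppose that (O1) fails. Pass to $A/P$ and take $I,u,w,c$ as in \eqref{eq:KR}. Choose $e\in I_+$ of norm one and put $a=eu^*$. Then
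$$
\|x_n^*a\theta(x_n)\|=\|x_n^*ewx_n\|\geq\|e(x_n^*wx_n)e\|-o(1)\geq c\|e(x_n^*x_n)e\|-o(1)\to c ,
$$
a contradiction.

Suppose that (O2) fails for $\pi$ and $u$. Put $M=\pi(A)''$, and define $\delta_n:L^2(M)\to\bigoplus_iL^2(M)$ by $\delta_n(\xi)=\pi(x_n)\xi-\xi\pi(x_n)$. We have $\|\delta_n\|\leq2$. For $b,b'\in\pi(A)\cap L^2(M)$,
$$
\|\delta_n(bb')\|\leq\|[\pi(x_n),b]\|\,\|b'\|_2+\|b\|_2\,\|[\pi(x_n),b']\|\to0 .
$$
Hence $\delta_n\to0$ pointwise, and $\pi(\theta(x_n))\xi-\pi(x_n)\xi=u\delta_n(u^*\xi)-\delta_n(\xi)\to0$. It follows that $\pi(x_n^*a\theta(x_n))\to\pi(a)$ strongly for all $a$, again a contradiction.
\end{proof}

\begin{cor}\label{cor:free}
(i) If $\alpha$ is strongly outer, so is $\alpha\otimes\beta$. \\
(ii) If $\alpha\otimes\id_{\W\otimes\K}$ is strongly outer, so is $\alpha$. \\
(iii) If $\alpha$ is strongly outer, a single $x$ satisfies \eqref{eq:free} for all $\theta=\alpha_g$ with $g\neq1$.
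\end{cor}
\begin{proof}
(i) Tensor $x$ with an approximate unit of $B$.

(ii) A failure of (O2) persists after tensoring $\pi$ with the tracial representation of $\W\otimes\K$. A failure of (O1) persists because, in \eqref{eq:KR}, $\|\Ad(w\otimes1)-\id\|\leq2\|w-c\|<2$.

(iii) Suppose that $x=(x_n)_n$ works for finitely many group elements and that $y$ works for one more. Since $y$ commutes with $A$, the element $w=x_n\odot y$ satisfies
$$
w^*a\alpha_g(w)=(x_n^*a\alpha_g(x_n))(y^*\alpha_g(y)),\qquad wa\alpha_g(w)^*=(x_na\alpha_g(x_n)^*)(y\alpha_g(y)^*)
$$
for all $g\in\Gamma$. For large $n$ it works approximately for all the given elements. Use induction and the diagonal argument.
\end{proof}

\section{Properties of amenable actions}\label{sec:amenable}

This section provides substitutes for Rohlin projections and for F{\o}lner sets. Let $z$ be a finitely supported function from $\Gamma$ to tuples in $A$. Write $\|z\|$ for the norm of the concatenation of all $z_g$, and put
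$$
\off(z)=\sum_{g\neq h}(\|z_g^*z_h\|+\|z_gz_h^*\|),\qquad \nu(z)=(\|z\|^2+\off(z))^{1/2}.
$$

\begin{lem}\label{lem:rohlin}
Let $\alpha$ be amenable and strongly outer. There is a sequence of such functions $z$, with $\|z\|\leq1$, along which
\begin{gather*}
\off(z)\to0,\qquad \nu(az-za)\to0,\qquad \nu(s\cdot z-z)\to0,\\
\sum_gz_g^*z_g\,a\to a,\qquad \sum_gz_gz_g^*\,a\to a
\end{gather*}
for all $a\in A$ and $s\in\Gamma$.
\end{lem}
\begin{proof}
Fix finitely many $a$ and $s$. For $p$ as in \eqref{eq:amenable}, approximate the $p_g^{1/2}$ strongly by bounded self-adjoint $\eta_g\in A$, with the same support in $\Gamma$. After replacing $\eta_g$ by $k\eta_gk$, where $k=\max\{1,\sum_g\eta_g^2\}^{-1/2}$, we have $\sum_g\eta_g^2\leq1$. By \eqref{eq:amenable}, $0$ is in the weak closure of the set of lists with entries
$$
\sum_g[a,\eta_g]^*[a,\eta_g],\quad \sum_g[a,\eta_g][a,\eta_g]^*,\quad \sum_g((s\cdot\eta)_g-\eta_g)^2,\quad \Bigl(1-\sum_g\eta_g^2\Bigr)a .
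$$
Some convex combination of the lists of $\eta^{(1)},\dots,\eta^{(q)}$, with weights $c_i$, is therefore small in norm. Put $\xi_g=(c_i^{1/2}\eta^{(i)}_g)_i$. Then $\|\xi\|\leq1$, the numbers $\|a\xi-\xi a\|$ and $\|s\cdot\xi-\xi\|$ are small, and $\sum_g\xi_g^*\xi_ga=\sum_g\xi_g\xi_g^*a$ is close to $a$.

Take $x=(x_n)_n$ from Corollary \ref{cor:free}(iii). For a finitely supported function $\zeta$, put $\zeta^n_g=\alpha_g(x_n)\odot\zeta_g$. As $n\to\infty$,
$$
(\zeta^n_g)^*\zeta^n_h\to\delta_{g,h}\zeta_g^*\zeta_g,\qquad \zeta^n_g(\zeta^n_h)^*\to\delta_{g,h}\zeta_g\zeta_g^* .
$$
Hence $\off(\zeta^n)\to0$ and $\nu(\zeta^n)\to\|\zeta\|$. Also $s\cdot\xi^n-\xi^n=(s\cdot\xi-\xi)^n$, and $a\xi^n-\xi^na-(a\xi-\xi a)^n\to0$. Take $z=\xi^n$ with $n$ large.
\end{proof}

Put $E=A\otimes c_0(\Gamma\times\N)\otimes\Z$. Let $\Gamma$ act on $E$ by $\alpha$ on $A$ and by left translation on $\Gamma$. On finitely supported elements of $E$, let $\Tr$ be the $A$-valued slice map given by counting measure and the trace $\tau_\Z$.

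\begin{lem}\label{lem:folner}
Let $\alpha$ be amenable, let $t\in(0,1]$, and let $A_0\subset A$ be countable. There are finitely supported positive contractions $D_n\in E$ such that $\|[D_n,a]\|\to0$ for $a\in A$, $\|s\cdot D_n-D_n\|\to0$ for $s\in\Gamma$, and
$$
\Tr(D_n^jaD_n^k)\,b\to\frac{t}{j+k+1}\,ab\qquad(j,k\geq1,\ a\in A_0\cup\{1\},\ b\in A_0).
$$
\end{lem}
\begin{proof}
Fix $\eps>0$, a finite symmetric set $\Gamma_0\ni1$, and finitely many $a,b,j,k$. Choose an integer $r>1/\eps$.

We first work in $Z(A^{**})$, using Namioka's level sets. For $p$ as in \eqref{eq:amenable}, choose $m\in\N$ so that $|\mathrm{supp}\,p|/m\to0$ along the net. Let $P(g,l)$ be the spectral projection of $p_g$ for $[l/m,\infty)$, where $l\geq1$. Then $\sum_lP(g,l)=\lfloor mp_g\rfloor$ and
$$
\sum_l|(s\cdot P-P)(g,l)|=\bigl|\lfloor m(s\cdot p)_g\rfloor-\lfloor mp_g\rfloor\bigr| .
$$
Write $\sum$ for the sum over $\Gamma\times\N$. We obtain $m^{-1}\sum P\to1$ and $m^{-1}\sum|s\cdot P-P|\to0$ ultraweakly. Put
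$$
P_i=\bigvee_{s\in\Gamma_0^i}s\cdot P,\qquad \bar d=\frac1r\sum_{i=1}^rP_i .
$$
Then $\|s\cdot\bar d-\bar d\|\leq1/r$ for $s\in\Gamma_0$. Also $P\leq\bar d^{\,j+k}\leq P_r$ and $m^{-1}\sum(P_r-P)\to0$. Hence $m^{-1}\sum\bar d^{\,j}a\bar d^{\,k}b\to ab$ ultraweakly.

Call a finitely supported positive contraction $d\in A\otimes c_0(\Gamma\times\N)$ \textit{admissible} if $\|[d,a]\|<\eps$ for the given $a$ and $\|s\cdot d-d\|<\eps$ for $s\in\Gamma_0$. We claim that each $\bar d$ is a $\sigma$-strong limit of admissible elements supported in $\mathrm{supp}\,\bar d$. Consider the positive contractions $d$ with this support that lie in a given convex neighbourhood of $\bar d$. They form a convex set with $\bar d$ in its ultraweak closure. Suppose that the image of this set under the linear map $d\mapsto([d,a],s\cdot d-d)_{a,s}$ misses the open $\eps$-ball. Then a functional of norm one has real part at least $\eps$ on the image, and hence at the image of $\bar d$. This is impossible, since the latter has norm at most $1/r$.

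By the claim and the Hahn-Banach theorem, there are admissible $d_i$, integers $m_i\geq1$ and convex weights $c_i$ with
$$
\Bigl\|\sum_i\frac{c_i}{m_i}\sum d_i^jad_i^kb-ab\Bigr\|<\eps
$$
for the given $a,b,j,k$. By shifting in $\N$, we may assume that the supports of the $d_i$ have disjoint projections to $\N$. The algebra $\Z$ contains a positive contraction with Lebesgue distribution \cite[Theorem 2.1]{Ror}. Functional calculus gives positive contractions $h_i\in\Z$ with $\tau_\Z(h_i^n)=tc_i/(m_i(n+1))$ for $n\geq1$. Then $D=\sum_id_i\otimes h_i$ satisfies the given conditions up to $\eps$.
\end{proof}

\section{Property (W)}\label{sec:W}

The following condition says that $N$ copies and $N+1$ copies of the identity map are almost equivalent.

\begin{dfn}
The action $\alpha$ has \textit{property (W)} if, for all finite $F\subset A$, finite $\Gamma_0\subset\Gamma$ and $\eps>0$, there are $N\in\N$ and a contraction $v\in M_{N+1,N}(A)$ such that
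$$
\|v(a\otimes1_N)v^*-a\otimes1_{N+1}\|<\eps,\quad \|v^*(a\otimes1_{N+1})v-a\otimes1_N\|<\eps,\quad \|\alpha_g(v)-v\|<\eps
$$
for $a\in F$ and $g\in\Gamma_0$.
\end{dfn}

\begin{lem}\label{lem:W}
The trivial action on $\W$ has property (W). If $\alpha$ has property (W), so does $\alpha\otimes\beta$.
\end{lem}
\begin{proof}
Let $Q$ be the universal UHF algebra, so that $Q\otimes\W\cong\W$. Take a central sequence of projections $q_N\in Q$ of trace $N/(N+1)$. It defines a projection of trace one in Kirchberg's central sequence algebra $F(Q\otimes\W)$. By \cite{Na1}, projections of the same positive trace in $F(\W)$ are Murray-von Neumann equivalent. So for some $N$ there is a contraction $v\in Q\otimes\W$ such that $v(q_N\otimes a)v^*$ is close to $1\otimes a$ and $v^*(1\otimes a)v$ is close to $q_N\otimes a$, for $a\in F$.

Write $Q=M_{N+1}\otimes Q$ with $q_N=(1_N\oplus0)\otimes1$. Apply to the entries of $vq_N$ an isomorphism $Q\otimes\W\to\W$ that maps $1\otimes a$ close to $a$ for $a\in F$. This proves the first assertion. For the second, tensor $v$ with an approximately invariant approximate unit of $B$.
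\end{proof}

Next we derive property (W) from $KK$-theory. Let $\Gamma$ and $A$ act coordinatewise on the left of the Hilbert module $\ell^2(A)$.

\begin{lem}\label{lem:module}
Let $A$ be simple, and let $\alpha$ be amenable and strongly outer. Let $H$ be a countably generated $\Gamma$-Hilbert $A$-module with a non-degenerate equivariant left action of $A$. Then there is an equivariant $A$-bimodule map $J:H\to\ell^2(A)_\infty$ preserving inner products.
\end{lem}
\begin{proof}
Let $\xi_1,\dots,\xi_n\in H$. The map $a\mapsto(\langle\xi_i,a\xi_j\rangle)_{i,j}$ from $A$ to $M_n(A)$ is nuclear, and the corner embedding $A\to M_n(A)$ is full. A full homomorphism approximately dominates every nuclear map \cite[Proposition 3.12]{G2}. That is, our map is a point-norm limit of maps $a\mapsto(\langle\eta_i,a\eta_j\rangle)_{i,j}$ with $\eta_i\in\ell^2(A)$. Multiplying on the left by an approximate unit, we may keep the $\eta_i$ bounded. Doing this for a dense sequence in $H$ and sending $a\xi_i$ to $a\eta_i$, we obtain a bimodule map $J_1:H\to\ell^2(A)_\infty$ preserving inner products.

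The maps $J_g=\alpha_g\circ J_1\circ g^{-1}$ have the same properties. For $z$ as in Section \ref{sec:amenable}, put $J_z\xi=(\sum_gz_{g,i}J_g\xi)_i$, regarded again as an element of $\ell^2(A)_\infty$. Then
$$
\Bigl\|\langle J_z\xi,J_z\eta\rangle-\Bigl\langle\xi,\sum_gz_g^*z_g\eta\Bigr\rangle\Bigr\|\leq\off(z)\|\xi\|\|\eta\| .
$$
In particular, $\|J_z\|\leq\nu(z)$. Moreover, $aJ_z\xi-J_za\xi=J_{az-za}\xi$ and $\alpha_s\circ J_z\circ s^{-1}=J_{s\cdot z}$. Apply Lemma \ref{lem:rohlin} and the diagonal argument.
\end{proof}

\begin{pro}\label{pro:KK}
Let $A$ be simple, and let $\alpha$ be amenable and strongly outer. If $KK^\Gamma(A,A)=0$, then $\alpha$ has property (W).
\end{pro}
\begin{proof}
The corner embedding $A\to A\otimes\K$ and the zero map, both with the trivial cocycle, form an anchored Cuntz pair of class zero. For this pair, the stable uniqueness theorem of Gabe and Szab\'o \cite[Theorem 5.4]{GS} gives the following. There are a countably generated $\Gamma$-Hilbert $A$-module $H$, an equivariant representation $\theta$ of $A$ on $H$, and unitaries $U_n\in1+\K(A\oplus H)$ such that
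$$
\|g\cdot U_n-U_n\|\to0,\qquad \|U_n\pi_1(a)U_n^*-\pi_0(a)\|\to0 .
$$
Here $\pi_1(a)=a\oplus\theta(a)$ and $\pi_0(a)=0\oplus\theta(a)$.

Put $H_0=\overline{\theta(A)H}$. Let $e_n$ be the image under $\pi_1$ of an approximately invariant approximate unit, and put $k_n=e_n(U_n-1)e_n\in\K(A\oplus H_0)$. Then $1+k_n=(1-e_n^2)+e_nU_ne_n$ is a contraction. Since $(e_n)_n$ is an approximate unit for both $\pi_0(A)$ and $\pi_1(A)$, we have $(1+k_n-U_n)\pi_1(a)\to0$ and $\pi_0(a)(1+k_n-U_n)\to0$. So for $k=k_n$ with $n$ large, the elements
$$
g\cdot k-k,\qquad(1+k)\pi_1(a)(1+k)^*-\pi_0(a),\qquad(1+k)^*\pi_0(a)(1+k)-\pi_1(a)
$$
have norm less than $\eps$ for $g\in\Gamma_0$ and $a\in F$. They all belong to $\K(A\oplus H_0)$.

Take $J$ for $H_0$ from Lemma \ref{lem:module}. Applying $\id_A\oplus J$ to rank-one operators gives an equivariant homomorphism $j:\K(A\oplus H_0)\to\K(A\oplus\ell^2(A))_\infty$. It fixes $a\oplus0$ and is a bimodule map for the left actions of $A$. Thus $j(k)$ satisfies the same estimates, with $\theta$ replaced by the coordinatewise action, and $\|1+j(k)\|\leq1$.

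Approximate a late term of $j(k)$ by a finite matrix. This gives $w\in1+M_{N+1}(A)$ of norm at most $1+\delta$, with $\delta$ as small as we like, satisfying these estimates for $a\otimes1_{N+1}$ and $0\oplus(a\otimes1_N)$. For a suitable $e$ from an approximate unit, $v=(1+\delta)^{-1}w^*(0\oplus(e\otimes1_N))$ is as required.
\end{proof}

\section{Uniqueness theorem}\label{sec:unique}

Put $L=\K(\ell^2(\Gamma\times\N))\otimes\Z$, and let $\lambda$ be the inner action on $L$ given by left translation. We call $(B,\beta)$ \textit{standard} if it has the form $(B_0\otimes L,\beta_0\otimes\lambda)$. In this section and the next, $(B,\beta)$ is standard.

Isometries on $\ell^2(\N)$ are invariant multipliers of $B$. Using them, we form direct sums $\Phi\oplus\Psi$ and multiples $n\Phi$ of equivariant homomorphisms $A\to B_\infty$. Write $\Phi\sim\Psi$ if a single contraction $v\in(B_\infty)^\beta$ satisfies \eqref{eq:inter}. Write $\Phi\precsim\Psi$ if such a contraction satisfies the first two equations of \eqref{eq:inter}. In the latter case, $\Omega(a)=(1-vv^*)\Psi(a)$ is an equivariant homomorphism and $\Psi\sim\Phi\oplus\Omega$. So the $\sim$-classes form an abelian monoid with algebraic preorder $\precsim$.

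For finite $F\subset A$ and $\Gamma_0\subset\Gamma$, let $\dist_{F,\Gamma_0}(\Phi,\Psi)$ be the infimum, over contractions $v\in B_\infty$, of
$$
\max_{a\in F,\,g\in\Gamma_0}\{\|v\Phi(a)v^*-\Psi(a)\|,\ \|v^*\Psi(a)v-\Phi(a)\|,\ \|\beta_g(v)-v\|\}.
$$
This is a pseudometric. It does not increase when a common summand is added, because every separable subset of $B_\infty$ has a unit in $(B_\infty)^\beta$. By the diagonal argument and Lemma \ref{lem:link}(iii), $\Phi\sim\Psi$ if and only if all these distances vanish. The next lemma is the equivariant form of an observation in \cite{G1}.

\begin{lem}\label{lem:unitary}
If $\Phi\sim\Psi$, there are unitaries $u_n\in1+B$ such that $u=(u_n)_n$ is invariant and $\Psi=\Ad(u)\circ\Phi$.
\end{lem}
\begin{proof}
Let $v$ implement the equivalence. Choose a sequence $s$ of isometries on $\ell^2(\N)$ whose ranges move out so quickly that $s^*$ annihilates $C^*(v,\Phi(A),\Psi(A))$. Then $v_1=s|v|$ and $v_2=sv^*$ are invariant contractions of square zero. Put $w_i=\exp(\frac\pi2(v_i-v_i^*))$. If $v_i^*v_ib=b$, then $w_ib=v_ib$. Hence $\Ad(w_1)\circ\Phi=s\Phi(\cdot)s^*=\Ad(w_2)\circ\Psi$. Take $u=w_2^*w_1$ and lift the exponentials.
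\end{proof}

\begin{lem}\label{lem:compare}
Let $\Phi,\Psi:A\to B_\infty$ be equivariant. Suppose that an invariant $x\in B_\infty^\rc$ satisfies $\|xx^*\|<1$, and that $x\Phi(a)=\Psi(a)x$ and $x^*x\Phi(a)=\Phi(a)$ for all $a$. Then $\Phi\precsim\Psi$.
\end{lem}
\begin{proof}
Let $l_i$ be the generating isometries of $\mathcal{O}_\infty$, and let $\mathcal{C}$ be the unital C$^*$-algebra generated by the semicircular elements $l_i+l_i^*$. Working termwise, put
$$
X_1=\sum_ix_i\otimes l_i,\qquad X_2=\sum_ix_i\otimes l_i^*,\qquad X=X_1+X_2 .
$$
Then $X_1^*X_1=x^*x\otimes1$ and $X_2X_2^*=xx^*\otimes1$. So $x\mapsto X$ is a well-defined map $B_\infty^\rc\to(B\otimes\mathcal{C})_\infty$ of norm at most $2$. In particular, $X$ is invariant and $X\Phi(a)=\Psi(a)X$, and $X^*X$ commutes with $\Phi(A)$.

Put $\delta=1-\|xx^*\|^{1/2}$. For $b=\Phi(a)h(X^*X)$ with $h$ continuous, we have $\|X_1b\|=\|b\|$, and so $\|Xb\|\geq\delta\|b\|$. This forces $b=0$ when $h$ is supported in $[0,\delta^2)$. Therefore $v=X\max\{X^*X,\delta^2\}^{-1/2}$ is an invariant contraction with $v\Phi(a)=\Psi(a)v$ and $v^*v\Phi(a)=\Phi(a)$.

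It remains to move $v$ into $B_\infty$. By Ozawa's theorem \cite[Theorem 4.1]{Oz}, $\mathcal{C}$ embeds unitally into an ultrapower of $\Z$. Passing to a subsequence and using $\Z\cong\Z^{\otimes\infty}$, we obtain a unital homomorphism $\mathcal{C}\to\Z_\infty\cap\Z'$. Since $B$ is standard and nuclear, this gives an equivariant homomorphism $\kappa:B\otimes\mathcal{C}\to B_\infty$ with $\kappa(b\otimes1)=b$.

Write $v=(v_n)_n$, $\Phi=(\varphi_n)_n$ and $\Psi=(\psi_n)_n$. The element $\kappa(v_n)$ satisfies the same estimates with respect to $\varphi_n$, $\psi_n$ and $\beta$ as $v_n$ does. Choosing a sufficiently late term of $\kappa(v_n)$ for each $n$ gives the required element of $B_\infty$.
\end{proof}

\begin{cor}\label{cor:unperf}
If $k\Phi\precsim l\Psi$ with $l<k$, then $\Phi\precsim\Psi$.
\end{cor}
\begin{proof}
Let the contraction $(v_{ij})\in M_{l,k}((B_\infty)^\beta)$ implement the subequivalence. The tuple $x=(k^{-1/2}v_{ij})_{i,j}$ satisfies the hypotheses of Lemma \ref{lem:compare}, with $\|xx^*\|\leq l/k$.
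\end{proof}

\begin{pro}\label{pro:average}
Let $\alpha$ be amenable and strongly outer. If $\Phi,\Psi:A\to B_\infty$ are equivariant and $\Phi\approx\Psi$, then $n\Phi\precsim(n+1)\Psi$ for all $n$.
\end{pro}
\begin{proof}
Let $x$ satisfy \eqref{eq:inter} with $\|x\|\leq1$. Each $x_g=\beta_g(x)$ satisfies it too. For $z$ as in Section \ref{sec:amenable}, put $X_z=\sum_gx_g\odot\Phi(z_g)$. The intertwining relations give
$$
X_z^*X_z=\sum_{g,h}\Phi(z_g^*z_h)\,x_g^*x_h,\qquad X_zX_z^*=\sum_{g,h}\Psi(z_gz_h^*)\,x_gx_h^* .
$$
The terms with $g=h$ add up to $\Phi(\sum_gz_g^*z_g)$ and $\Psi(\sum_gz_gz_g^*)$. The other terms contribute at most $\off(z)$. In particular, $\|X_z\|\leq\nu(z)$. Also
$$
\Psi(a)X_z-X_z\Phi(a)=X_{az-za},\qquad \beta_s(X_z)=X_{s\cdot z}.
$$
By Lemma \ref{lem:rohlin} and the diagonal argument, there is an \emph{invariant} $y\in B_\infty^\rc$ with $\|y\|\leq1$ satisfying \eqref{eq:inter}.

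Now consider $((n+1)^{-1/2}y_i\otimes e_{kl})_{i,k,l}$, where $k\leq n+1$ and $l\leq n$. It intertwines $n\Phi$ and $(n+1)\Psi$. Its two inner products are $y^*y\otimes1_n$ and $\frac{n}{n+1}yy^*\otimes1_{n+1}$. So Lemma \ref{lem:compare} applies.
\end{proof}

\begin{thm}\label{thm:unique}
Let $\alpha$ be amenable and strongly outer with property (W). Let $\Phi,\Psi:A\to B_\infty$ be equivariant with $\Phi\approx\Psi$. Assume that for every $m$ there is an equivariant $\Theta:A\to B_\infty$ with $m\Theta\approx\Phi$. Then $\Phi\sim\Psi$.
\end{thm}
\begin{proof}
Fix $F$, $\Gamma_0$ and $\eps$, and write $\dist=\dist_{F,\Gamma_0}$. Take $N$ and $v$ from property (W). For any equivariant $\Omega$, the matrix $\Omega(v)$ shows that $\dist(N\Omega,(N+1)\Omega)\leq\eps$. Adding a common summand, we get
\begin{equation}\label{eq:small}
\dist(\Xi,\Xi\oplus\Omega)\leq\eps\quad\text{whenever}\quad N\Omega\precsim\Xi .
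\end{equation}

Put $m=3N+1$ and take $\Theta$ with $m\Theta\approx\Phi$. By Proposition \ref{pro:average},
$$
2m(m-1)\Theta\precsim(2m-1)\Phi,\qquad(2m+1)\Phi\precsim2m(m+1)\Theta .
$$
Corollary \ref{cor:unperf} gives $(m-1)\Theta\precsim\Phi\precsim(m+1)\Theta$. Put $\Xi=(m-1)\Theta$ and write $\Phi\sim\Xi\oplus\Omega$. Then $\Xi\oplus\Omega\precsim\Xi\oplus2\Theta$, and by induction $\Xi\oplus k\Omega\precsim\Xi\oplus2k\Theta$ for all $k$. For $k=m+2$ this yields $(m+2)\Omega\precsim3(m+1)\Theta$. Hence $\Omega\precsim3\Theta$ by Corollary \ref{cor:unperf}.

Thus $N\Omega\precsim\Xi$, and $\dist(\Xi,\Phi)\leq\eps$ by \eqref{eq:small}. Since $m\Theta\approx\Psi$, the same argument gives $\dist(\Xi,\Psi)\leq\eps$. Therefore $\dist(\Phi,\Psi)\leq2\eps$.
\end{proof}

\section{Existence theorem}\label{sec:exist}

In this section $\alpha$ is amenable, and $\varphi:A\to B$ is a homomorphism such that
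\begin{equation}\label{eq:weakeq}
\varphi_g:=\beta_g\circ\varphi\circ\alpha_g^{-1}\approx\varphi\qquad(g\in\Gamma).
\end{equation}
We replace $\varphi$ by an equivariant map into $B_\infty$, starting with the cone over $A$.

Let $I$ be $(0,1]$ or $(0,1)$. For $\chi\in C_0(I)_+$, define $S_\chi:C_0(I)\otimes A\to A$ and $R_\chi:A\to C_0(I)\otimes A$ by
$$
S_\chi(h\otimes a)=\Bigl(\int_0^1\chi h\Bigr)a,\qquad R_\chi(a)=\chi\otimes a .
$$
A homomorphism $\rho:C_0(I)\otimes A\to B_\infty$ has \textit{mass $t$ over $\varphi$} if $(tS_\chi,R_\chi)$ links $\varphi$ to $\rho$ for every $\chi$. Concatenation shows the following:
\begin{equation}\label{eq:multiple}
\text{if $(S,R)$ links $\Phi$ to $\Psi$, then $(mS,R)$ links $\Phi$ to $m\Psi$.}
\end{equation}
So if $\rho$ has mass $t$, then $m\rho$ has mass $mt$.

\begin{lem}\label{lem:mass}
If $\rho,\rho':C_0(0,1)\otimes A\to B_\infty$ have the same mass $t>0$ over $\varphi$, then $\rho\approx\rho'$.
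\end{lem}
\begin{proof}
Let $\chi_1,\dots,\chi_{n-1}$ be the piecewise linear hat functions at the points $j/n$. Put $V_n=\sum_jnR_{\chi_j}S_{\chi_j}$. By Lemma \ref{lem:link}(ii), $(V_n,V_n)$ links $\rho$ to $\rho'$. Since $V_n\to\id$ in the point-norm topology, so does $(\id,\id)$.
\end{proof}

\begin{lem}\label{lem:cone}
For every $t\in(0,1]$ there is an equivariant homomorphism $\rho_t:C_0(0,1]\otimes A\to B_\infty$ of mass $t$ over $\varphi$.
\end{lem}
\begin{proof}
Take $D_n$ from Lemma \ref{lem:folner}, for a countable dense set $A_0$ containing an approximate unit. Then $\sigma(h\otimes a)=(h(D_n)a)_n$ defines an equivariant homomorphism $C_0(0,1]\otimes A\to E_\infty$. Regard $E$ as the diagonal subalgebra of $A\otimes L$. Fix $o\in\Gamma\times\N$ and put $p=e_{oo}\otimes1_\Z\in L$. We claim that $\sigma$, as a map into $(A\otimes L)_\infty$, has mass $t$ over $a\mapsto a\otimes p$.

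By the Dixmier property \cite{HZ}, $\tau_\Z(\cdot)1$ is a point-norm limit of convex combinations $\sum_lc_l\Ad(w_l^*)$ of inner automorphisms of $\Z$. Let $u_n=(c_l^{1/2}e_{io}\otimes w_l)_{i,l}$, where $i$ runs through the support of $D_n$. Then $u_npu_n^*$ is the characteristic function of that support. If the convex combinations are chosen accurately enough, then
$$
\|u_n^*D_n^jaD_n^ku_n-\Tr(D_n^jaD_n^k)\otimes p\|\to0\qquad(j,k\geq1,\ a\in A_0\cup\{1\}).
$$
Let $q$ be a real polynomial with $q(0)=0$, and let $e\in A_0$ belong to the approximate unit. Put $y_n=q(D_n)u_ne$. Then $y_n^*y_n\to t(\int q^2)e^2\otimes p$ and $y_ny_n^*=q(D_n)e^2q(D_n)$, so $y=(y_n)_n$ is bounded. Furthermore,
$$
y^*\sigma(h\otimes a)y=t\Bigl(\int q^2h\Bigr)eae\otimes p,\qquad y(a\otimes p)y^*=\sigma(q^2\otimes eae).
$$
These identities hold first for polynomials $h$ and $a\in A_0$, and then in general by continuity. The functions $q^2$ are dense in $C_0(0,1]_+$, so the claim follows from Lemma \ref{lem:link}.

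Let $\pi_0:E\to B\otimes L$ be the restriction of $\varphi\otimes\id_L$. Let $\pi:E\to B\otimes L$ be the map that applies $\varphi_g\otimes\id_\Z$ to the diagonal entry at $(g,l)$. Then $\pi$ is equivariant for $\beta\otimes\lambda$. By \eqref{eq:weakeq}, diagonal tuples of norm at most one implement $\pi_0\approx\pi$. Choosing them accurately enough at each term of the sequence, we get $\pi_0\circ\sigma\approx\pi\circ\sigma$. Thus $\pi\circ\sigma$ is equivariant and has mass $t$ over $\varphi(\cdot)\otimes p$.

Finally, $(\Gamma\times\N)^2\cong\Gamma\times\N$ as $\Gamma$-sets, and $\Z\otimes\Z\cong\Z$. This gives an equivariant isomorphism $\kappa:B\otimes L\to B$. The map $b\mapsto\kappa(b\otimes p)$ is given by a Hilbert space isometry and a unital endomorphism of $\Z$. The latter is approximately inner, so this map is $\approx\id_B$. Put $\rho_t=\kappa\circ\pi\circ\sigma$.
\end{proof}

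\begin{thm}\label{thm:exist}
Let $\alpha$ be amenable and strongly outer with property (W), and let $\varphi$ satisfy \eqref{eq:weakeq}. For every $m\in\N$ there is an equivariant homomorphism $\Theta:A\to B_\infty$ with $m\Theta\approx\varphi$.
\end{thm}
\begin{proof}
Put $t=1/m$ and $\rho=\rho_t$. For a function $h$, write $\check h(r)=h(1-r)$. Consider on $C_0(0,1)\otimes A$ the maps $\rho$, $h\otimes a\mapsto\rho(\check h\otimes a)$, and $n\rho_{t/n}$ for $n\in\N$. All are equivariant and have mass $t$, so they are $\approx$-equivalent by Lemma \ref{lem:mass}. The action $\id\otimes\alpha$ on $C_0(0,1)\otimes A$ is amenable and strongly outer with property (W), by Corollary \ref{cor:free} and Lemma \ref{lem:W}. By Theorem \ref{thm:unique} and Lemma \ref{lem:unitary}, there is an invariant unitary $u$ with
$$
u\rho(h\otimes a)u^*=\rho(\check h\otimes a)\qquad(h\in C_0(0,1),\ a\in A).
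$$

Choose a continuous $f:[0,1]\to[0,1]$ that vanishes near $0$ and satisfies $f+\check f=1$. Put $k=(f-f^2)^{1/2}\in C_0(0,1)$. Then $\check k=k$, so $u$ commutes with $\rho(k\otimes a)$. Define
$$
\Theta(a)=\begin{pmatrix}\rho(f\otimes a)&\rho(k\otimes a)u^*\\ u\rho(k\otimes a)&\rho(f\otimes a)\end{pmatrix}\in M_2(B_\infty).
$$
This map is equivariant and preserves adjoints. It is multiplicative, because $f^2+k^2=f$ and
$$
\rho(f\otimes a)u\rho(k\otimes b)=\rho(fk\otimes ab)u=u\rho((1-f)k\otimes ab).
$$
Identify $M_2(B_\infty)$ with $B_\infty$ by means of invariant isometries $s_1$ and $s_2$.

Choose $\chi\in C_0(0,1]_+$ equal to $1$ on the support of $f$. Let $y$ implement the link $(tS_\chi,R_\chi)$ from $\varphi$ to $\rho$. For $e\in A_+$, let $x$ be the concatenation of $\Theta(e)s_1y$ and $\Theta(e)s_2y$. Since $\int f=1/2$, we have
\begin{align*}
x^*\Theta(a)x&=2y^*\rho(f\otimes eae)y=t\varphi(eae),\\
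x\varphi(a)x^*&=\Theta(e)\,\mathrm{diag}(\rho(\chi\otimes a),\rho(\chi\otimes a))\,\Theta(e)=\Theta(eae).
\end{align*}
By Lemma \ref{lem:link}(i), $(t\,\id,\id)$ links $\varphi$ to $\Theta$. By \eqref{eq:multiple}, $\varphi\approx m\Theta$.
\end{proof}

\section{Characterization and cocycle conjugacy}\label{sec:main}

We now combine existence and uniqueness. The following theorem does not depend on Theorem \ref{thm:known}.

\begin{thm}\label{thm:core}
Let $\alpha$ and $\beta$ be amenable strongly outer actions with property (W). Let $\varphi:A\otimes\Z\otimes\K\to B\otimes\Z\otimes\K$ be an isomorphism such that $T(\varphi)$ is equivariant. Then $T(\varphi)$ is induced by a cocycle conjugacy from $\alpha\otimes\id_{\Z\otimes\K}$ to $\beta\otimes\id_{\Z\otimes\K}$.
\end{thm}
\begin{proof}
Since $L\cong\Z\otimes\K$ and $\lambda$ is inner, we may replace the actions by $\alpha\otimes\lambda$ and $\beta\otimes\lambda$. After renaming, $(A,\alpha)$ and $(B,\beta)$ are standard and $\varphi:A\to B$ is an isomorphism. Proposition \ref{pro:trivial}, applied to $\varphi^{-1}\circ\varphi_g$, gives \eqref{eq:weakeq}. By Theorems \ref{thm:exist} and \ref{thm:unique}, there is an equivariant $\Phi:A\to B_\infty$ with $\Phi\approx\varphi$, and any two such maps are unitarily equivalent as in Lemma \ref{lem:unitary}. The same holds for $\varphi^{-1}$, $\id_A$ and $\id_B$.

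We pass from $B_\infty$ to $B$ as in \cite[Theorem 4.10]{Sz2}. Lift $\Phi$ to completely positive contractions $\Phi_n:A\to B$. For every sequence $n_k\to\infty$, the map $(\Phi_{n_k})_k$ is equivariant and $\approx\varphi$. Hence any two such reindexings are conjugate by an invariant unitary. It follows that, for given finite sets and a given tolerance, any two sufficiently late terms $\Phi_n$ are approximately conjugate by an approximately invariant unitary in $1+B$.

Fix increasing finite sets $F_k\subset A$ with dense union and $\Gamma_k\subset\Gamma$ with union $\Gamma$. We can choose $n_1<n_2<\cdots$ and unitaries $r_k\in1+B$ with
$$
\|r_k\Phi_{n_{k+1}}(a)r_k^*-\Phi_{n_k}(a)\|<2^{-k},\qquad\|\beta_g(r_k)-r_k\|<2^{-k}\qquad(a\in F_k,\ g\in\Gamma_k).
$$
Put $w_k=r_1\cdots r_{k-1}$. The limits
$$
\varphi'(a)=\lim_kw_k\Phi_{n_k}(a)w_k^*,\qquad u_g=\lim_kw_k\beta_g(w_k)^*\in1+B
$$
define a cocycle morphism $(\varphi',u)$ with $\varphi'\approx\varphi$. In the same way we obtain $(\psi',v)$ from $B$ to $A$ with $\psi'\approx\varphi^{-1}$ and $v_g=\lim_kw_k'\alpha_g(w_k')^*$.

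The composition is $(\psi'\circ\varphi',c)$, where $c_g=\psi'(u_g)v_g$. The unitaries $z_k=\psi'(w_k)w_k'$ satisfy $z_k\alpha_g(z_k)^*\to c_g$. So $(\Ad(z_k^*)\circ\psi'\circ\varphi')_k$ is an equivariant map into $A_\infty$, and it is $\approx\id_A$. By uniqueness, it equals $(\Ad(y_k))_k$ for approximately invariant unitaries $y_k\in1+A$. Therefore
$$
\Ad(z_ky_k)(a)\to\psi'(\varphi'(a)),\qquad z_ky_k\alpha_g(z_ky_k)^*\to c_g .
$$
This says that the composition is properly approximately inner. So is the other composition, by symmetry. In this situation Szab\'o's two-sided intertwining theorem \cite[Section 4]{Sz2} states that $(\varphi',u)$ is approximately unitarily equivalent to a cocycle conjugacy. That conjugacy induces $T(\varphi')$, which equals $T(\varphi)$ by Lemma \ref{lem:link}(iv).
\end{proof}

\begin{thm}\label{thm:A}
Let $\alpha$ and $\beta$ be amenable strongly outer actions of $\Gamma$ on separable nuclear C$^*$-algebras $A$ and $B$. An isomorphism $T(B)\to T(A)$ of topological cones is induced by a cocycle conjugacy from $\alpha\otimes\id_{\W\otimes\K}$ to $\beta\otimes\id_{\W\otimes\K}$ if and only if it is equivariant.
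\end{thm}
\begin{proof}
Inner automorphisms fix all traces, which gives necessity. Conversely, realize the cone isomorphism by an isomorphism $A\otimes\W\otimes\K\to B\otimes\W\otimes\K$, using Theorem \ref{thm:known}. Part (i) suffices if $A$ and $B$ are simple. The actions $\alpha\otimes\id_\W$ and $\beta\otimes\id_\W$ are amenable and strongly outer with property (W), by Corollary \ref{cor:free} and Lemma \ref{lem:W}. Since $\W\cong\W\otimes\Z$, Theorem \ref{thm:core} applies.
\end{proof}

The Bernoulli shift $\mu^\Gamma$ is strongly outer (see \cite[Section 8]{Na2}). This leads to a statement with no outerness hypothesis.

\begin{cor}\label{cor:absorb}
Let $\alpha$ and $\beta$ be amenable. \\
(i) $\alpha\otimes\mu^\Gamma\otimes\id_{\W\otimes\K}$ and $\beta\otimes\mu^\Gamma\otimes\id_{\W\otimes\K}$ are cocycle conjugate if and only if $T(A)$ and $T(B)$ are equivariantly isomorphic. \\
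(ii) $\alpha\otimes\id_{\W\otimes\K}$ is cocycle conjugate to $\alpha\otimes\mu^\Gamma\otimes\id_{\W\otimes\K}$ if and only if $\alpha$ is strongly outer.
\end{cor}
\begin{proof}
By Corollary \ref{cor:free}(i), $\alpha\otimes\mu^\Gamma$ is strongly outer. It induces the same action on traces as $\alpha$. So Theorem \ref{thm:A} gives (i) and the ``if'' part of (ii). Strong outerness is invariant under cocycle conjugacy, so Corollary \ref{cor:free}(ii) gives the ``only if'' part.
\end{proof}

For simple algebras we can remove $\K$ by recording the norms $\|\tau\|\in[0,\infty]$ of traces.

\begin{lem}\label{lem:destab}
Let $A$ and $B$ be non-unital, simple, $\Z$-stable and $KK$-equivalent to $0$. Let $(\varphi,u)$ be a cocycle conjugacy from $\alpha\otimes\id_\K$ to $\beta\otimes\id_\K$ such that the induced map $T(B)\to T(A)$ preserves norms. Then $\alpha$ and $\beta$ are cocycle conjugate.
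\end{lem}
\begin{proof}
Put $p=1\otimes e_{11}$ and $q=\varphi(1\otimes e_{11})$ in $M(B\otimes\K)$. We claim that the Hilbert modules $p(B\otimes\K)$ and $q(B\otimes\K)$ are isomorphic. If $B$ has no non-zero densely finite trace, then $A$ and $B$ are purely infinite \cite{Ror} and non-unital, hence stable. The claim then follows from \cite{Br}.

Otherwise $B$ is stably projectionless, with stable rank one and strict comparison (\cite{CE}, \cite{EGLN}). Take strictly positive elements $a\in A$ and $b\in B$. The ranks of $\varphi(a\otimes e_{11})$ and $b\otimes e_{11}$ at a trace $\tau$ both equal $\|\tau\|$. So these elements are Cuntz equivalent \cite[Section 6]{ERS}, and the claim follows from \cite[Theorem 3]{CEI}.

Take $w\in M(B\otimes\K)$ with $w^*w=q$ and $ww^*=p$. The map $a\mapsto w\varphi(a\otimes e_{11})w^*$ and the cocycle $wu_g\beta_g(w)^*$ form a cocycle conjugacy onto $B\otimes e_{11}$.
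\end{proof}

Theorem \ref{thm:A} and Lemma \ref{lem:destab} give the following.

\begin{cor}\label{cor:simple}
Let $A$ and $B$ be simple, and let $\alpha$ and $\beta$ be amenable and strongly outer. Then $\alpha\otimes\id_\W$ and $\beta\otimes\id_\W$ are cocycle conjugate if and only if there is an equivariant norm preserving isomorphism $T(B)\to T(A)$. For unital $A$ and $B$, this means that the actions on the tracial state spaces are conjugate by an affine homeomorphism.
\end{cor}

\begin{thm}\label{thm:B}
Let $\alpha$ be an amenable strongly outer action of $\Gamma$ on a non-unital simple separable nuclear C$^*$-algebra $A$. Then $\alpha\otimes\id_\Z$ is cocycle conjugate to $\alpha\otimes\id_\W$ if and only if $KK^\Gamma(A,A)=0$.
\end{thm}
\begin{proof}
The algebra $A\otimes\Z$ is $KK^\Gamma$-equivalent to $A$, and $A\otimes\W$ is $KK^\Gamma$-equivalent to $0$. This gives necessity.

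Suppose that $KK^\Gamma(A,A)=0$. Then $KK(A,A)=0$. By Theorem \ref{thm:known}(i), there is an isomorphism $A\otimes\Z\otimes\K\to A\otimes\W\otimes\Z\otimes\K$ inducing the identity on $T(A)$. Both $\alpha$ and $\alpha\otimes\id_\W$ have property (W), by Proposition \ref{pro:KK} and Lemma \ref{lem:W}. Apply Theorem \ref{thm:core} and Lemma \ref{lem:destab}.
\end{proof}

\begin{cor}\label{cor:W}
Let $\gamma$ be a strongly outer action of a countable discrete amenable group $\Gamma$ on $\W$. The following are equivalent. \\
(i) $\gamma$ is cocycle conjugate to $\mu^\Gamma\otimes\id_\W$. \\
(ii) $(\W,\gamma|_H)$ is $KK^H$-equivalent to $0$ for every finite subgroup $H\subset\Gamma$. \\
(iii) $(\W,\gamma)$ is $KK^\Gamma$-equivalent to $0$. \\
If $\Gamma$ is torsion-free, these conditions always hold.
\end{cor}
\begin{proof}
Clearly (i) implies (ii). For amenable $\Gamma$, a morphism in $KK^\Gamma$ is invertible if its restrictions to all finite subgroups are invertible (\cite{HK} and \cite[Theorem 8.5]{MN}). So (ii) implies (iii).

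Assume (iii). By \cite{Sz3}, every action of a countable amenable group on a simple separable nuclear $\Z$-stable C$^*$-algebra with finitely many rays of extremal traces absorbs $\id_\Z$. Hence $\gamma$ is cocycle conjugate to $\gamma\otimes\id_\Z$, and so to $\gamma\otimes\id_\W$ by Theorem \ref{thm:B}. Corollary \ref{cor:simple} now gives (i). If $\Gamma$ is torsion-free, (ii) only says that $KK(\W,\W)=0$.
\end{proof}

\begin{rem}
(1) The same proof shows that strongly outer actions of a countable torsion-free amenable group on $\W\otimes\K$ are classified by the homomorphism $\Gamma\to\mathbb{R}_{>0}$ by which they scale the trace. \\
(2) By Corollary \ref{cor:absorb}(ii), an amenable action that is not strongly outer is never determined by its action on traces, even after tensoring with $\id_{\W\otimes\K}$. We do not classify such actions. For outer $\W$-absorbing actions of finite groups on $\W$, see \cite{Na4}.
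\end{rem}

\end{document}
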